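\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fs}{f^\star}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\KL}{\operatorname{KL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Interpolation is benign for Breiman's random forests\\ in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Breiman's Random Forest (RF) averages CART trees that are fully grown on bootstrap samples. Each tree reproduces the noise of its sample, and the same noise decides where the tree cuts. Existing consistency theorems get around this dependence by changing the algorithm. We analyze it unchanged, with the default parameters for regression, and prove that it is consistent when the data contain a growing number of irrelevant features. The dimension may be any positive power of the sample size, or even $\exp((\log n)^a)$ with $a>0$ small. We assume uniform inputs, bounded independent noise with a bounded density, and a regression function that greedy cuts can detect, such as an additive one. In this regime a single tree predicts like a random draw from the conditional law of the response, and the errors of two trees become uncorrelated. It follows that the median of the trees interpolates the data exactly and is consistent. In dimension at least $n^3$, Breiman's classifier also interpolates and is Bayes consistent. The proof shows that a greedy cut spends all its freedom on sorting the responses, so that none is left to overfit the inputs.
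\end{abstract}

\section{Introduction}

A Random Forest \citep{breiman2001} draws bootstrap samples, grows a CART tree \citep{cart} on each until the leaves hold a handful of observations, and averages the trees. No individual tree is consistent. Whether their average is has been a basic theoretical question about the method since it was introduced.

Positive answers are known for modified algorithms. Some use partitions that ignore the responses \citep{bdl2008}. Others separate the responses that build a tree from those that label it, and grow it on a vanishing fraction of the data \citep{wager2018,bettinger2026}. For unconstrained CART cuts, consistency has been proved when the depth is limited or the leaves grow with the sample size \citep{sbv2015,chi2022,elie2022,klusowski2024}. The theorem of \citet{sbv2015} on fully grown trees needs subsamples of size $o(n/\log n)$, together with a hypothesis on the dependence between noise and partitions. In the other direction, \citet{csw2026} have shown that the unmodified RF is inconsistent with a single covariate, for every fixed node size. An earlier counterexample in classification is in \cite{bdl2008}.

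The question is also one about benign overfitting. \citet{wyner2017} argued that forests generalize although they interpolate. \citet{abs2023} proved this for Median RF, whose cuts do not depend on the responses. For Breiman RF they verified a necessary condition and reported experiments, in which the variance falls as the dimension grows. This recalls linear regression, where many unimportant directions absorb the noise \citep{bartlett2020}. In the same spirit, \citet{mentch2022} observed that appending noise features can improve bagging, and \citet{soonaye2026} proved a regularizing effect of such features on population trees. To our knowledge, no consistency theorem is available for the algorithm itself on noisy data.

\medskip\noindent\textbf{Contributions and outline.}
We study Breiman RF when the dimension $d$ grows with the sample size $n$. The bootstrap, the CART criterion, the midpoint thresholds and the bounded node size are all kept.
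\begin{itemize}
\item Consistency (Section~\ref{sec:cons}). The forest is consistent when $(\log n)^a\le\log d=o(n)$. More precisely, the law of the tree predictions converges to the conditional law of the response.
\item Interpolation (Section~\ref{sec:interp}). Consistency coexists with exact interpolation for the median of the trees and for the majority vote, and with a vanishing training error for the mean of subsampled trees.
\item Information budget (Section~\ref{sec:budget}). We compare the number of nats needed to describe a cut with the information that it carries about the responses. Greediness makes them match, and this forces training inputs to behave like test inputs.
\end{itemize}
The results do not cover a fixed dimension, nor the forest without any resampling considered in \cite{abs2023}. Proofs are in Appendix~\ref{app}.

\section{Setting}

\paragraph{Framework}
The sample consists of $n$ independent copies $(X_i,Y_i)$ of $(X,Y)$, where $X$ is uniform on $[0,1]^d$ and $\fs(x)=\E[Y|X=x]$. Both $d$ and $\fs$ may depend on $n$. An estimator $\hat f$ is \emph{consistent} if $\mathcal R(\hat f)=\E(\hat f(X)-\fs(X))^2\to0$.

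\paragraph{Estimator}
A tree first draws weights $w_1,\dots,w_n$. These are the multiplicities in a bootstrap sample of size $n$, or the indicators of a uniform subsample of size $\lfloor\rho n\rfloor$ with $\rho\in(0,1)$ fixed. Let $I=\{i:w_i>0\}$. We identify a node with the set $S\subset I$ of observations in its cell, and write $W_S$ for their total weight and $\bar Y_S$ for their weighted mean. The \emph{gain} of a split $S=P\cup Q$ is the decrease in the weighted sum of squares,
\begin{equation}\label{eq:gain}
\Delta(P)=\frac{W_PW_Q}{W_S}(\bar Y_P-\bar Y_Q)^2=\frac{W_S}{W_PW_Q}\Big(\sum_{i\in P}w_i(Y_i-\bar Y_S)\Big)^2.
\end{equation}
Each node draws a uniform permutation of the features, whose first $q$ entries are the \emph{candidates} ($q$ is \texttt{mtry}). The node is cut so as to maximize the gain over all candidates and all midpoints between consecutive observations. Ties go to the earliest candidate, then to the lowest threshold. Every node with $|S|>s$ is split, where $s\ge1$ is fixed. Smaller nodes may be split or not. The tree is \emph{fully grown} if $s=1$.

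The prediction $f_n(x,\Theta)$ is the weighted mean in the leaf of $x$, where $\Theta$ collects the weights and the permutations. The forest $f_{M,n}$ averages $M$ trees with independent $\Theta$, and $f_{\infty,n}=\E_\Theta f_n(\cdot,\Theta)$.

\paragraph{Assumptions}
The constants below do not depend on $n$.
\begin{description}
\item[(H1)] For some $a,\gamma>0$, we have $(\log n)^a\le\log d=o(n)$ and $q\ge\gamma d$, and at least $\gamma d$ features are \emph{irrelevant}, meaning that $\fs$ does not depend on them.
\item[(H2)] We have $|\fs|\le F$. For each $\zeta>0$ there is $K_\zeta$ such that, for every box $A$,
\[
\operatorname{Var}(\fs(X)\mid X\in A)\le\zeta+K_\zeta\sup_{j,t}\big|\operatorname{Cov}(\fs(X),\1_{X^{(j)}\le t}\mid X\in A)\big|.
\]
\item[(H3)] $Y=\fs(X)+\varepsilon$, where $\varepsilon$ is independent of $X$ and has a fixed law with a bounded density, mean $0$, variance $\sigma^2$ and finite moments of all orders.
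\end{description}
The usual defaults $q=\lfloor d/3\rfloor$ and $q=d$ satisfy the condition on $q$. Assumption (H2) says that greedy cuts can see the signal. It holds for bounded additive functions $\sum_jf_j(x^{(j)})$ whose total variations sum to at most $V$, the model of \cite{klusowski2024}. Indeed, the variance is then $\sum_j\int\operatorname{Cov}(\fs,\1_{X^{(j)}>t}\mid A)\,df_j(t)$, so $K_\zeta=V$ works. By uniform approximation it holds for a fixed continuous additive function, the model of \cite{sbv2015}. For bounded $\fs$ it also follows from the sufficient impurity decrease condition of \cite{chi2022}, since the impurity decrease of a cut is at most $2F$ times the absolute covariance.

\section{Consistency of Breiman RF}\label{sec:cons}

\begin{theorem}\label{th:cons}
Assume (H1)--(H3) and that $\varepsilon$ is bounded. Then $f_{\infty,n}$ is consistent. Moreover, uniformly in $M\ge1$,
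\[
\mathcal R(f_{M,n})=\frac{\sigma^2}{M}+o(1).
\]
\end{theorem}

One tree thus has excess risk $\sigma^2$, like the nearest neighbor rule in fixed dimension, and averaging removes all of it. The number of trees may tend to infinity at any speed. The noise need not be symmetric. Theorem~\ref{th:cons} follows from a description of the law of the tree predictions, which also holds for unbounded noise such as Gaussian noise.

\begin{theorem}\label{th:law}
Assume (H1)--(H3). For every bounded Lipschitz function $g$,
\[
\E\Big(\E_\Theta\,g(f_n(X,\Theta))-\E[g(Y)|X]\Big)^2\to0.
\]
\end{theorem}

The trees therefore estimate the whole conditional law, which is the aim of quantile regression forests \citep{meinshausen2006}. Theorem~\ref{th:law} is also a form of the distributional generalization that \citet{nakkiran2020} conjectured for interpolating methods.

Irrelevant features can be supplied by the user, as in the augmented bagging of \cite{mentch2022}. The following is a special case of Theorem~\ref{th:cons}.

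\begin{corollary}
Let $\fs$ be continuous and additive on $[0,1]^{d_0}$, with $d_0$ fixed, and let the noise be bounded and satisfy (H3). Append $\lceil n^\alpha\rceil$ independent uniform features to every training and test input, for some $\alpha>0$. Then the infinite Breiman RF with $q=\lfloor d/3\rfloor$ or $q=d$ is consistent.
\end{corollary}

For $d_0=1$, the same forest without the extra features is inconsistent \citep{csw2026}. Features that carry no information can thus make an inconsistent method consistent.

\section{Interpolation}\label{sec:interp}

An estimator \emph{interpolates} if $\hat f(X_i)=Y_i$ for all $i$. A fully grown tree does so on its own sample, and each observation belongs to more than half of the bootstrap samples. Let $f^{\rm med}_n(x)$ be the smallest median of $f_n(x,\Theta)$ given the data.

\begin{theorem}\label{th:interp}
Assume (H1)--(H3) and that the trees are fully grown.
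\begin{enumerate}
\item With the bootstrap, $f_n^{\rm med}$ interpolates. If $0$ is the unique median of $\varepsilon$, then $f_n^{\rm med}(X)-\fs(X)\to0$ in probability, and also in $L^2$ if $\varepsilon$ is bounded.
\item If $\varepsilon$ is bounded, there are subsampling ratios $\rho_n\to1$ for which $\max_i|f_{\infty,n}(X_i)-Y_i|\to0$ and $\mathcal R(f_{\infty,n})\to0$.
\end{enumerate}
\end{theorem}

For binary responses, \eqref{eq:gain} is the Gini criterion up to a factor, and the median is the majority vote. The interpolating rule is then Breiman's own classifier, the one discussed in \cite{wyner2017}.

\begin{theorem}\label{th:class}
Let $Y\in\{0,1\}$. Assume (H1), (H2) and $d\ge n^3$, and use fully grown trees with the bootstrap. Then $\mathcal R(f_{\infty,n})\to0$. The majority vote $\1_{f_{\infty,n}>1/2}$ interpolates, and its error probability exceeds the Bayes error by $o(1)$.
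\end{theorem}

\section{The information budget of a greedy tree}\label{sec:budget}

Write $\ell=\log d$. Choosing among $d$ features provides about $\ell$ nats, enough to sort about $\ell$ responses. Most of the noise should therefore be fitted by $O(n/\ell)$ cuts, and we first isolate them. In this section (H1)--(H3) are in force, ``w.h.p.'' means with probability tending to one, and $C$ depends only on the model and the algorithm.

\paragraph{Pruned trees}
A \emph{pruning} is a rooted subtree such that the decision to stop at a node depends only on the data, the weights, and the permutations at that node and its ancestors. Prunings are used only in the analysis. Fix $p>\max(4,10/a)$, and set $\xi_i=(w_i(1+|Y_i|))^p$ and $\xi(S)=\sum_{i\in S}\xi_i$. Given $\delta\in(0,1/2)$ and $c,\kappa\in(0,1)$, call a node $S$
\begin{itemize}
\item \emph{heavy} if $\xi(S)>|S|/\delta$;
\item \emph{concentrated} if an interval of length $\delta$ contains more than $(1-\delta)|S|$ of its responses;
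\item \emph{short} if $|S|<\kappa\ell$;
\item \emph{stalled} if it is none of these and its cut has gain less than $c\min(|S|,\ell)$.
\end{itemize}
The pruning $\cT_\delta$ stops each branch at its first node of one of these four kinds.

\begin{lemma}\label{lem:prune}
For each $\delta$ one can choose $c,\kappa$ and $K$ such that, w.h.p., $\cT_\delta$ has at most $Kn/\ell$ cuts, and its leaves that are not concentrated contain at most $C\delta n$ observations.
\end{lemma}

\paragraph{Budget and information}
Fix a resolution $\beta\in(0,1)$. The \emph{class} of observation $i$ is $z_i=(\lfloor Y_i/\beta\rfloor,w_i)$. Let $\nu_S$ be the unweighted empirical law of the classes in $S$, and let $H$ denote entropy. Consider a cut $v$ that splits $S$ into $P$ and $Q$. Put $m_v=|S|$, and let $\rk_v$ be the position of the chosen feature in the permutation. The \emph{information} and the \emph{budget} of $v$ are
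\[
J_v=|S|H(\nu_S)-|P|H(\nu_P)-|Q|H(\nu_Q),\qquad
b_v=\begin{cases}\log(1+d/m_v)&\text{if }m_v>\ell^2,\\ \log\rk_v&\text{if }m_v\le\ell^2.\end{cases}
\]
We call $v$ \emph{large} in the first case and \emph{small} in the second. Always $J_v\ge0$ and $b_v\le\ell$. The division by $m_v$ reflects the end-cut preference of CART \citep{cart}. A large node may lose many thin slices in a row, and their order need not be described.

\begin{proposition}[Greedy cuts spend their budget]\label{prop:budget}
For all $\delta$ and $\eta>0$ there is $\beta\le\delta$ such that $\sum_{v\in\cT_\delta}(b_v-J_v)^+\le\eta n$ w.h.p.
\end{proposition}

Describing $\cT_\delta$ may take order $n$ nats, too many for a uniform law of large numbers. The next result shows that only the unspent part of the budget counts.

\begin{proposition}[Training inputs behave like test inputs]\label{prop:transfer}
Fix $K,\beta$ and $\eta\in(0,1/2)$. Let $\cT$ be a pruning that w.h.p.\ has at most $Kn/\ell$ cuts and satisfies $\sum_{v\in\cT}(b_v-J_v)^+\le\eta n$. Let $I'\subset\{1,\dots,n\}$, and let $h:[0,1]^d\to[-1,1]$ be determined by the observations outside $I'$. With probability at least $1-\eta-o(1)$, uniformly in $I'$ and $h$,
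\[
\Big|\sum_{i\in I\cap I'}\Big(\varphi(X_i)h(X_i)-\int\varphi h\Big)\Big|\le C\sqrt\eta\,n
\]
for every $\varphi:[0,1]^d\to[-1,1]$ that is constant on the leaves of $\cT$.
\end{proposition}

\begin{proposition}[The last cuts are harmless]\label{prop:approx}
Let $g$ be $1$-Lipschitz with $|g|\le1$. There are functions $\varphi$, bounded by $1$ and constant on the leaves of $\cT_\delta$, such that
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\E\Big[\int|g(f_n(\cdot,\Theta))-\varphi|+\frac1n\sum_{i\in I}|g(Y_i)-\varphi(X_i)|\Big]=0.
\]
\end{proposition}

Theorem~\ref{th:law} follows by taking for $h$ the error of a second tree. The correlation of the two errors at a test input can then be evaluated at observations that are in the first sample and out of the second. There the first tree returns the response, whose noise the second tree has never seen.

\section{Conclusion}

With enough irrelevant features, Breiman RF needs neither pruning, honesty nor small subsamples to be consistent. Greediness, the usual obstacle to its analysis, drives the proof: since each cut is optimal for the responses, the partition is uninformative about the training inputs. Several questions are left open here. The argument gives no rate, and it uses the independence of the features and the condition $q\ge\gamma d$. For unbounded noise it controls the median of the trees but not their mean. Finally, it draws its diversity from resampling, so it does not decide whether feature subsampling alone is enough.

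\begin{thebibliography}{99}\small
\bibitem[Arnould et~al.(2023)]{abs2023} L.~Arnould, C.~Boyer, E.~Scornet. Is interpolation benign for random forest regression? \emph{AISTATS}, 2023. arXiv:2202.03688.
\bibitem[Barron and Cover(1991)]{barron1991} A.~Barron, T.~Cover. Minimum complexity density estimation. \emph{IEEE Trans. Inform. Theory} 37, 1991.
\bibitem[Bartlett et~al.(2020)]{bartlett2020} P.~Bartlett, P.~Long, G.~Lugosi, A.~Tsigler. Benign overfitting in linear regression. \emph{PNAS} 117, 2020.
\bibitem[Bettinger and Portier(2026)]{bettinger2026} J.~Bettinger, F.~Portier. A new look at forests: the double bootstrap random forest. arXiv:2612.09941, 2026.
\bibitem[Biau et~al.(2008)]{bdl2008} G.~Biau, L.~Devroye, G.~Lugosi. Consistency of random forests and other averaging classifiers. \emph{JMLR} 9, 2008.
\bibitem[Breiman(2001)]{breiman2001} L.~Breiman. Random forests. \emph{Machine Learning} 45, 2001.
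\bibitem[Breiman et~al.(1984)]{cart} L.~Breiman, J.~Friedman, R.~Olshen, C.~Stone. \emph{Classification and Regression Trees}. Wadsworth, 1984.
\bibitem[Chetverikov et~al.(2026)]{csw2026} D.~Chetverikov, A.~Shaikh, D.~Wilhelm. Inconsistency of deep random forests. arXiv:2612.06569, 2026.
\bibitem[Chi et~al.(2022)]{chi2022} C.-M.~Chi, P.~Vossler, Y.~Fan, J.~Lv. Asymptotic properties of high-dimensional random forests. \emph{Ann. Statist.} 50, 2022.
\bibitem[Cover and Thomas(2006)]{cover} T.~Cover, J.~Thomas. \emph{Elements of Information Theory}, 2nd ed. Wiley, 2006.
\bibitem[Devroye et~al.(1996)]{dgl} L.~Devroye, L.~Gy\"orfi, G.~Lugosi. \emph{A Probabilistic Theory of Pattern Recognition}. Springer, 1996.
\bibitem[Elie-Dit-Cosaque and Maume-Deschamps(2022)]{elie2022} K.~Elie-Dit-Cosaque, V.~Maume-Deschamps. Random forest estimation of conditional distribution functions and conditional quantiles. \emph{Electron. J. Stat.} 16, 2022.
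\bibitem[Klusowski and Tian(2024)]{klusowski2024} J.~Klusowski, P.~Tian. Large scale prediction with decision trees. \emph{JASA} 119, 2024.
\bibitem[Meinshausen(2006)]{meinshausen2006} N.~Meinshausen. Quantile regression forests. \emph{JMLR} 7, 2006.
\bibitem[Mentch and Zhou(2022)]{mentch2022} L.~Mentch, S.~Zhou. Getting better from worse: augmented bagging and a cautionary tale of variable importance. \emph{JMLR} 23, 2022.
\bibitem[Nakkiran and Bansal(2020)]{nakkiran2020} P.~Nakkiran, Y.~Bansal. Distributional generalization: a new kind of generalization. arXiv:2009.08092, 2020.
\bibitem[Ordentlich and Weinberger(2005)]{ow2005} E.~Ordentlich, M.~Weinberger. A distribution dependent refinement of Pinsker's inequality. \emph{IEEE Trans. Inform. Theory} 51, 2005.
\bibitem[Scornet et~al.(2015)]{sbv2015} E.~Scornet, G.~Biau, J.-P.~Vert. Consistency of random forests. \emph{Ann. Statist.} 43, 2015.
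\bibitem[Soonaye et~al.(2026)]{soonaye2026} F.~Soonaye, R.~Pinot, E.~Scornet. Noise features as a regularization mechanism in random forests: a population analysis of tree complexity and MDI. arXiv:2612.13104, 2026.
\bibitem[Wager and Athey(2018)]{wager2018} S.~Wager, S.~Athey. Estimation and inference of heterogeneous treatment effects using random forests. \emph{JASA} 113, 2018.
\bibitem[Wyner et~al.(2017)]{wyner2017} A.~Wyner, M.~Olson, J.~Bleich, D.~Mease. Explaining the success of AdaBoost and random forests as interpolating classifiers. \emph{JMLR} 18, 2017.
\end{thebibliography}

\appendix
\section{Proofs}\label{app}

\subsection{Notation and preliminary results}

All parameters are fixed before $n\to\infty$, and $n$ is taken large. We write $\mu$ for volume, $H_2$ for binary entropy, and $L=\log^2n$. By (H1), every power of $\log n$ is bounded by a power of $\ell$, and every power of $\ell$ is $d^{o(1)}$. We use the following count several times. If the leaves of a binary tree carry total mass $m$, then at most $m/t$ cuts have two children of mass at least $t$.

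The weights are i.i.d.\ Poisson or Bernoulli variables conditioned on their sum, an event of probability at least $1/(n+1)$. For i.i.d.\ terms with bounded fourth moments, the law of large numbers fails with probability $O(n^{-2})$, so it survives this conditioning. In particular $|I|\ge n/C$ and $\xi(I)\le Cn$ w.h.p.

Let $\pi_t$ be the law of $z_i$ given $\fs(X_i)=t$ and $w_i>0$, under the unconditioned weights. Before Section~\ref{app:approx} we use only three consequences of (H3): the law of $Y$ given $X$ depends only on $\fs(X)$, its moments are bounded, and $\pi_t(z)$ is Lipschitz in $t$. They also hold for binary responses.

A \emph{family} in a set $S$ of size $m$ is a collection of subsets of a common size $k\in[1,m-1]$. Its \emph{density} is its cardinality divided by $\binom mk$. A feature \emph{realizes} it if the $k$ lowest observations of $S$ along that feature form a member.

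\begin{lemma}[Available splits]\label{lem:avail}
Give each $S\subset I$ a list of at most $4^{|S|}$ families, determined by the responses and weights. W.h.p., at every split node, of size $m$ say, each listed family of density $\varrho\ge mL/q$ is realized by one of the first $\lceil mL/\varrho\rceil$ candidates.
\end{lemma}

\begin{proof}
Given the responses and weights, the irrelevant features realize a family independently, each with probability $\varrho$. By Chernoff's bound, fewer than $\varrho\gamma d/2$ do so with probability at most $e^{-\gamma mL/8}$. Since $\sum_{m\ge2}(4n)^me^{-\gamma mL/8}\to0$, w.h.p.\ this happens for no set and no such family. Given such data, the fresh permutation at a node puts no realizing feature in its first $\lceil mL/\varrho\rceil$ positions with probability at most $e^{-\gamma mL/2}$. Sum over the list and over the at most $n$ cuts.
\end{proof}

We always list the families with one member. The tie rule then shows that, w.h.p., every cut with a child of size $k$ satisfies
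\begin{equation}\label{eq:rank}
\rk_v\le2m_vL\binom{m_v}{k}.
\end{equation}
(If the density condition fails, this follows from $\rk_v\le q$.)

The next lemma is a variant of the greedy approximation argument of \cite{klusowski2024}. Let $\fs_A$ be the mean of $\fs$ on a cell $A$. The partition at depth $D$ includes the leaves of smaller depth.

\begin{lemma}[The signal is fitted early]\label{lem:signal}
For each $\zeta>0$ there is $D$ such that, with probability at least $1-\zeta-o(1)$, we have $\sum_{i\in I}|\fs(X_i)-\fs_{A(i)}|\le\zeta n$, where $A(i)$ is the cell of $X_i$ at depth $D$.
\end{lemma}

\begin{proof}
Intersections of $D+1$ axis-parallel half-spaces pick out at most $(2d(n+1))^{D+1}=e^{o(n)}$ subsets of the sample. By symmetrization, the weighted and unweighted empirical averages of $\1_A$, $Y\1_A$, $\fs\1_A$ and $(\fs)^2\1_A$ differ from their expectations by $o_P(1)$, uniformly over such boxes.

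Put $\Gamma(A)=\max_{j,t}|\int_A(\fs-\fs_A)\1_{x^{(j)}\le t}|$. By \eqref{eq:gain}, in every cell $A$ of depth less than $D$ the maximizing feature offers a gain of at least $W_I(\Gamma(A)^2/\mu(A)-o_P(1))$. For cells of volume bounded below this follows from the uniform convergence. For the others, including those left unsplit, it follows from $\Gamma(A)^2/\mu(A)\le F^2\mu(A)$.

That feature is a candidate with probability at least $\gamma$, and all gains sum to at most $\sum w_iY_i^2$. Hence at some depth less than $D$ we have $\E\sum_A\Gamma(A)^2/\mu(A)\le C/D+o(1)$. By Cauchy--Schwarz and (H2), for every $\zeta'>0$,
\[
\E\sum_A\int_A(\fs-\fs_A)^2\le\zeta'+K_{\zeta'}\sqrt{C/D}+o(1).
\]
The left side decreases with depth. Take $\zeta'$ small and then $D$ large. Markov's inequality, uniform convergence and Cauchy--Schwarz give the claim.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:prune} (Size of the pruned tree)}

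Call a node \emph{regular} if it is neither heavy nor concentrated. A regular node $S$ of size $m$ has $W_S\le m/\delta$ and $\bar Y_S^2\le1/\delta$. It contains a set $S^+$ of at least $\delta m/2$ observations on which $Y_i-\bar Y_S$ has constant sign and absolute value at least $\delta/2$.

\paragraph{Stalled nodes with $m\le\sqrt d$}
Let $k=\lfloor c_0\min(m,\ell)\rfloor$, where $c_0\le\delta/4$ and $c_0\log(4/\delta)\le1/4$. The $k$-subsets of $S^+$ have density at least $(\delta/4)^k\ge d^{-1/4}$, and each has gain at least $k\delta^2/4$. By Lemma~\ref{lem:avail}, if $c\le c_0\delta^2/8$ then w.h.p.\ no such node is stalled, whatever $\kappa$.

\paragraph{Stalled nodes with $m>\sqrt d$}
Take also $c\le\delta^4/3000$. Fix an observation $i$ and an irrelevant feature $j$. Let $\mathcal A$ be the event that $i\in I$ and that its leaf in $\cT_\delta$ is stalled and larger than $\sqrt d$. We prove $\P(\mathcal A)\to0$, so that these leaves hold $o_P(n)$ observations.

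Call a cut \emph{balanced} if each child gets at least one eighth of the observations. Let $\mathcal B$ be the event that feature $j$ makes a balanced cut on the path of $i$. A path has at most $8\log n$ balanced cuts and the irrelevant features are exchangeable, so
\begin{equation}\label{eq:B}
\P(\mathcal B)\le8\log n/(\gamma d).
\end{equation}
Grow a \emph{muted} tree with the same weights and permutations, in which feature $j$ offers no cut. Let $\mathcal A'$ be the analogue of $\mathcal A$ for it. Let $S_0\supset\dots\supset S_\tau$ be the regular nodes larger than $\sqrt d$ on its pruned path to $i$, including the leaf if it qualifies. These sets are independent of the variables $U_k=X_k^{(j)}$. Let $\mathcal O$ be the event that:
\begin{enumerate}
\item[(a)] each of $[0,1/4]$ and $[3/4,1]$ contains $U_k$ for at least one eighth of each $S_t$, and $(1/4,3/4)$ contains $U_k$ for at least one quarter of $S_\tau^+$;
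\item[(b)] on each $S_t$, all cuts along $j$ with threshold outside $(1/4,3/4)$ have gain less than $c\ell$.
\end{enumerate}
We claim $\P(\mathcal O)\to1$. Hoeffding's inequality gives (a). For (b), condition on everything except the $U_k$. For each of the choices $y_k=1$, $y_k=w_k$ and $y_k=w_kY_k$, set
\[
Z_t(u)=\sum_{k\in S_t}y_k(\1_{U_k\le u}-u).
\]
Since $S_t$ is not heavy, Rosenthal's inequality gives $\E|Z_t(u_0)|^p\le C_\delta(|S_t|u_0)^{p/2}$ for $1/|S_t|\le u_0\le1/4$. The process $Z_t(u)/(1-u)$ is a martingale in $u$, and $\sup_{u\le u_0}|Z_t(u)|$ is a submartingale as $t$ decreases. Two applications of Doob's inequality give
\[
\P\Big(\max_{t'\ge t}\sup_{u\le u_0}|Z_{t'}(u)|>R\sqrt{|S_t|u_0}\Big)\le C_\delta R^{-p}.
\]
Use this with $R=\ell^{1/5}$, for dyadic $u_0$ and for the first $S_t$ in each dyadic range of sizes. There are $O(\log^2n)=o(R^p)$ choices. So w.h.p.\ $|Z_t(u)|\le CR\sqrt{1+|S_t|u}$ for all $t$ and $u\le1/4$.

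Suppose that $P=\{k\in S_t:U_k\le u\}$ is nonempty. The choice $y_k=1$ yields $1+|S_t|u\le CR^2|P|$. The other two choices then yield $|\sum_Pw_k(Y_k-\bar Y_{S_t})|\le C_\delta R^2\sqrt{|P|}$. By (a) and \eqref{eq:gain}, $\Delta(P)\le C_\delta R^4<c\ell$. The upper end is symmetric, and the claim follows.

The two paths agree until $j$ is first chosen. On $\mathcal O$, if this happens at some $S_t$ with gain at least $c\ell$, then the cut is balanced. If $\mathcal A$ holds and $j$ is not chosen above the stalled leaf, then $\mathcal A'$ holds. Therefore
\begin{equation}\label{eq:A1}
\P(\mathcal A)\le\P(\mathcal A')+\P(\mathcal B)+o(1).
\end{equation}
A regular muted node stalls when its candidates all lie in a certain set containing $j$. Hence, given $\mathcal A'$, feature $j$ is a candidate at $S_\tau$ with probability at least $q/d\ge\gamma$.

Work on $\mathcal A'\cap\mathcal O$, and condition on everything except the positions of those $U_k$ that lie in $(1/4,3/4)$. Let $m=|S_\tau|$. For the threshold $1/2$, the sum in \eqref{eq:gain} is a constant plus a sum of independent symmetric signs with coefficients $w_k|Y_k-\bar Y_{S_\tau}|/2$. At least $\delta m/8$ of the coefficients are at least $\delta/4$. Arrange these in $r=\lfloor\ell/10\rfloor$ groups of size at least $\delta m/(16r)$. By the Paley--Zygmund inequality, each group sum exceeds half its standard deviation, in the direction of the constant, with probability at least $3/32$. The sum of the remaining terms does not point the other way with probability at least $1/2$. So with probability at least $\frac12(3/32)^r\ge d^{-1/2}$, the total has absolute value at least $\delta^{3/2}\sqrt{rm}/32$, and the gain is at least $\delta^4r/256\ge c\ell$.

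If this happens and $j$ is a candidate at $S_\tau$, then $j$ is first chosen at or before $S_\tau$, with gain at least $c\ell$. Thus
\[
\P(\mathcal B)\ge d^{-1/2}\big(\gamma\P(\mathcal A')-o(1)\big).
\]
With \eqref{eq:B} and \eqref{eq:A1}, this proves $\P(\mathcal A)\to0$.

\paragraph{Counting}
The gains sum to at most $\xi(I)$, so w.h.p.
\begin{equation}\label{eq:summin}
\sum_{v\in\cT_\delta}\min(m_v,\ell)\le Cn/c.
\end{equation}
There are thus at most $Cn/(c\kappa\ell)$ cuts. Heavy leaves hold at most $\delta\xi(I)$ observations. For short leaves, fix an integer $r$. By \eqref{eq:summin}, those whose $r$ nearest ancestors all have size below $\ell$ hold at most $Cn/(cr)$ observations. The others lie within $r$ levels of one of the at most $Cn/(c\ell)$ cuts with $m_v\ge\ell$, and hold at most $2^r\kappa Cn/c$ observations. Choose $r$ and then $\kappa$ so that both bounds are below $\delta n$.\qed

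\subsection{Proof of Proposition~\ref{prop:budget} (Greedy cuts spend their budget)}

Consider a cut of $\cT_\delta$, with node $S$ of size $m$, smaller child $P$ of size $k$, and other child $Q$. If $\xi(P)>A_0\ell$, then $m\ge\delta A_0\ell$, so both children have $\xi$-mass at least $\delta A_0\ell/2$. Such cuts have total budget at most $Cn/(\delta A_0)$, which is below $\eta n/2$ for a large constant $A_0$. It suffices to prove $b_v\le J_v+\eta'\ell$ for every other cut, where $\eta'=\eta/(2K)$.

Assume then $k\le W_P\le\xi(P)\le A_0\ell$. By \eqref{eq:gain} and Cauchy--Schwarz,
\[
c\kappa\ell\le\Delta(P)\le C_\delta\sum_Pw_i(1+Y_i^2)\le C_\delta\sqrt{kA_0\ell},
\]
so $k\ge c_1\ell$ for a constant $c_1>0$. At most $A_0$ observations of $P$ have $\xi_i>\ell$, so only $O(\sqrt\ell)$ classes occur in $P$. We now choose $\theta$ small, and afterwards $\beta$. Call a class $z$ occurring in $P$ \emph{shared} if $\theta\le\nu_Q(z)/\nu_P(z)\le1/\theta$.

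\paragraph{Case 1: shared classes have $\nu_P$-mass less than $\theta$}
The set $E=\{z:\nu_Q(z)<\theta\nu_P(z)\}$ then has $\nu_P(E)\ge1-2\theta$ and $\nu_Q(E)\le\theta$. If $m>k/\sqrt\theta$, then $\nu_S(E)\le2\sqrt\theta$, and for small $\theta$,
\[
J_v\ge k\KL(\nu_P\|\nu_S)\ge c_1\ell\Big((1-2\theta)\log\frac1{2\sqrt\theta}-\log2\Big)\ge\ell\ge b_v.
\]
Otherwise $m\le A_0\ell/\sqrt\theta$, so the cut is small. The ratio $J_v/m$ is the mutual information between class and child, and the class predicts the child with error at most $2\theta$. By Fano's inequality,
\[
J_v\ge mH_2(k/m)-mH_2(2\theta)\ge\log\binom mk-\frac{A_0H_2(2\theta)}{\sqrt\theta}\,\ell.
\]
For small $\theta$ the last term is below $\eta'\ell/2$, and \eqref{eq:rank} concludes.

\paragraph{Case 2: shared classes have $\nu_P$-mass at least $\theta$}
We construct better splits that are almost as frequent as $P$, using the method of types \citep{cover}. Let $k_z$ and $l_z$ be the class counts in $P$ and $Q$. The subsets of $S$ with given class counts form a family, called a \emph{type}. We list all types in Lemma~\ref{lem:avail}. For $1\le k\le m$ one has $(8k)^{-1/2}\le\binom mke^{-mH_2(k/m)}\le1$. Hence the type of $P$ has density
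\begin{equation}\label{eq:type}
\prod_z\binom{k_z+l_z}{k_z}\Big/\binom mk\ge e^{-J_v}(8k)^{-O(\sqrt\ell)}=e^{-J_v-o(\ell)}.
\end{equation}
Round the responses to $y_i=\beta\lfloor Y_i/\beta\rfloor$. Let $\bar y_P,\bar y_Q$ and $\tilde\Delta$ be the resulting means and gain. Put $\omega=|\bar y_P-\bar y_Q|$ and $y_0=(\bar y_P+\bar y_Q)/2$. For shared $z$ let $t_z=\lfloor\theta^2k_z\rfloor$. Since $l_z\ge\theta k_z$, we have $t_z\le\min(k_z,l_z)/2$. The $t_z$ sum to at least $\theta^3k/2$. Keep the classes on one side of $y_0$, chosen so that their $t_z$ sum to some $t\in[\theta^3k/4,\theta^2k]$. Move $t_z$ observations of each kept class into the child whose mean is on that side. Call the new split $P'\cup Q'$. Then $W_{P'}\le2A_0\ell$.

A move from $Q$ to $P$ multiplies the left side of \eqref{eq:type} by $\frac{l_z}{k_z+1}\frac{|P|+1}{|Q|}$, evaluated at the current counts. This is at least $\theta/4$, and the same holds for a move in the other direction. For small $\theta$, the type of $P'$ therefore has density at least $e^{-J_v-\eta'\ell/2-o(\ell)}$.

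With the old means as centers, the moves lower the sum of squares by $2\omega\sum w_i|y_i-y_0|$, where sums run over the moved observations. Recentering $P'$ lowers it by a further $(\sum w_i(y_i-\bar y_P))^2/W_{P'}$. Either $\sum w_i|y_i-y_0|\ge t\omega/4$, or the triangle inequality gives $|\sum w_i(y_i-\bar y_P)|\ge t\omega/4$. In both cases the gain rises by at least $t^2\omega^2/(32A_0\ell)$. Since $\tilde\Delta(P)\le A_0\ell\omega^2$,
\[
\tilde\Delta(P')\ge(1+c_2)\tilde\Delta(P),
\]
where $c_2>0$ does not depend on $\beta$. Now $\tilde\Delta$ is constant on types, and $|\sqrt\Delta-\sqrt{\tilde\Delta}|\le\beta\sqrt{2A_0\ell}$ on the two types involved. Also $\Delta(P)\ge c\kappa\ell$. For small $\beta$, every set of the type of $P'$ thus has a larger true gain than $P$.

No candidate can then realize this type, so its density is below $mL/q$ by Lemma~\ref{lem:avail}. Together with $J_v\ge0$, this gives $J_v\ge\log^+(d/m)-\eta'\ell/2-o(\ell)$. Every cut has $b_v\le\log^+(d/m)+2\log\ell$, and the claim follows.\qed

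\subsection{A dictionary of trees}

A \emph{coloring} is a map from $[0,1]^d$ to a fixed finite set.

\begin{lemma}\label{lem:dict}
Let $\cT$ be a pruning with at most $N=\lfloor Kn/\ell\rfloor$ cuts w.h.p. The tree can be constructed together with a finite dictionary of colorings $\chi$ and weights $\mathsf p(\chi)$, with $\sum\mathsf p(\chi)\le1$, that is independent of the data and of $w$ and has the following property w.h.p. Every coloring that is constant on the leaves of $\cT$ agrees, outside a set of volume $o(1)$ containing $o(n)$ observations, with some $\chi$ such that
\[
\log\frac1{\mathsf p(\chi)}\le\sum_{v\in\cT}b_v+o(n).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reordering the large cuts.}
Large cuts with the same value of $\lfloor\log_2m_v\rfloor$ form chains, because a node cannot share this value with both its children. Call the maximal chains \emph{segments}. Segments with the same value have disjoint cells. Each cut in a segment removes a half-space, sends the removed part to a side subtree, and passes the rest on. At the last cut, either child may serve as the side.

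Let $R$ be the first cell of a segment. Divide its cuts greedily into at most $2L^2+1$ consecutive \emph{batches}, each of which is a single cut or removes a volume of at most $\mu(R)/L^2$. Within each batch, sort the cuts by feature index, keeping the order of cuts on the same feature. Each cut keeps its threshold and its side subtree.

A point changes leaf only if, in some batch that it enters, it lies in removed half-spaces of two different features. Suppose that a batch starts from a cell $R'$ and removes volume $u$. The coordinates are independent on $R'$. For independent events, the probability that at least two occur is at most the square of the probability that at least one does. The affected volume is therefore at most $u^2/\mu(R')\le u$, and it is zero for a single cut.

In a segment, the batches with $\mu(R')\ge\mu(R)/L$ affect a total of at most $\sum u/L\le\mu(R)/L$. The later ones affect at most $\sum u\le\mu(R)/L$. Over all segments, the leaves change on a volume of at most $2(1+\log_2n)/L=o(1)$.

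The reordering is determined before any permutation at a small node is drawn. Take independent uniform permutations $\Sigma_e$, indexed by the binary words $e$. At each small node of $\cT$ use $\Sigma_e$, where $e$ is its address in the reordered tree. This does not change the joint law of the data and the tree.

\emph{Step 2: discretization.}
Let $n'=\lceil n\ell\rceil$. On a given set of $n'$ points, a colored tree is determined by its shape, its features, its colors and the number of points in each leaf. With at most $N$ cuts, the choices other than the features number at most $e^{O(N)}\binom{n'+N}N=e^{o(n)}$. The features give at most $d^N\le e^{Kn}$ choices. Let $\mathcal E$ be the class of sets on which two such colored trees disagree. It picks out $e^{O(n)}$ subsets of any $n'$ points. By the Vapnik--Chervonenkis inequality \citep{dgl}, there is a deterministic set $\Xi$ of $n'$ points whose empirical measure is within $O(\ell^{-1/2})$ of $\mu$ on $\mathcal E$. Colored trees that agree on $\Xi$ thus agree outside a volume $o(1)$.

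Next, if $\alpha_n\to0$, then w.h.p.\ all sets in $\mathcal E$ of volume at most $\alpha_n$ contain $o(n)$ observations. To see this, let $r=\lfloor\min(\ell,1/\alpha_n)\rfloor$ and add $(r-1)n$ independent uniform points. If such a set contains at least $\zeta n$ observations, then with probability at least $1/2$ it contains at most $3n$ of all $rn$ points. After a random permutation, a fixed set of at most $3n$ points has at least $\zeta n$ members among the first $n$ with probability at most $2^{3n}r^{-\zeta n}$. A union bound gives probability at most $e^{O(n)}r^{-\zeta n}\to0$.

\emph{Step 3: coding.}
A \emph{description} of a reordered tree consists of:
\begin{enumerate}
\item[(a)] its shape, colors and leaf counts on $\Xi$, with marks showing the small cuts and the start of each batch;
\item[(b)] the multiset of features of each batch;
\item[(c)] the rank of each small cut.
\end{enumerate}
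Given $(\Sigma_e)$, a description determines all the features, hence the coloring on $\Xi$. For each description that some tree satisfies, put the coloring of one such tree in the dictionary. There are $Q_n=e^{o(n)}$ choices for (a). Give the description the weight
\[
\mathsf p=\frac1{Q_n}\prod_{\text{batches}}\binom{d+r-1}{r}^{-1}\prod_{v\text{ small}}\frac1{(1+\ell)\rk_v},
\]
where $r$ now denotes the number of cuts in the batch. These weights sum to at most one.

For a large cut $v$ of $\cT$, let $r_v$ be the size of its batch. We have $\binom{d+r-1}r\le(e(1+d/r))^r$ and $1+d/r\le(1+d/m)(1+m/r)$. Hence
\[
\log\frac1{\mathsf p}\le\sum_vb_v+\sum_{v\text{ large}}\log(1+m_v/r_v)+o(n).
\]
Counting batches gives $\sum m_v/r_v\le(2L^2+1)(1+\log_2n)n$. By concavity, the second sum is at most $N\log(1+\ell^{O(1)}n/N)=o(n)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:transfer} (Training and test inputs)}

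We use a weighted union bound over likelihood ratios, as in minimum description length theory \citep{barron1991}. Put $\Lambda=-\sum_{i\in I}\log\pi_{\fs(X_i)}(z_i)$.

\paragraph{Smoothing}
For a class $z=(k,w)$ let $\psi(z)=e^{-|k|-w}/2$, so that $\sum\psi\le1$. Choose a finite set of classes $\mathcal Z$ such that $-\sum_{i\in I:z_i\notin\mathcal Z}\log(\eta\psi(z_i))\le\eta n$ w.h.p. For a law $\nu$, define the subprobability $\nu^*=(1-\eta)\nu\1_{\mathcal Z}+\eta\psi$. Then, for any laws $\nu_i$,
\begin{equation}\label{eq:smooth}
-\sum_{i\in I}\log\nu_i^*(z_i)\le-\sum_{i\in I}\log\nu_i(z_i)+3\eta n.
\end{equation}
The functions $\log\nu^*$ coincide outside $\mathcal Z$. On $\mathcal Z$ they are bounded, and Lipschitz in $\nu$. A finite set of them therefore approximates all of them within $\eta$.

\paragraph{The budget is covered}
Use Gibbs' inequality, then Lemma~\ref{lem:signal} with this Lipschitz property, then \eqref{eq:smooth}. They give a depth $D$ whose cells $A$ satisfy, with probability at least $1-\eta-o(1)$,
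\[
\sum_A|A|H(\nu_A)\le-\sum_{i\in I}\log\pi^*_{\fs_{A(i)}}(z_i)\le\Lambda+4\eta n.
\]
Enlarge $\cT$ to contain the first $D$ levels. This refines its partition and adds at most $2^D=o(n/\ell)$ cuts. Let $\mathcal H=\sum_B|B|H(\nu_B)$, where $B$ runs over its leaves. The $J_v$ of depth at least $D$ sum to $\sum_A|A|H(\nu_A)-\mathcal H$. By the hypothesis,
\begin{equation}\label{eq:covered}
\sum_vb_v\le\Lambda-\mathcal H+6\eta n.
\end{equation}

\paragraph{The likelihood ratio}
Take as colors the pairs made of one of the approximating subprobabilities and a point in an $\eta$-grid of $[-1,1]$. Use the dictionary of Lemma~\ref{lem:dict}. For a fixed coloring $\chi(x)=(\nu^x,\phi(x))$ and $\lambda\in\{0,\pm\sqrt\eta\}$, set
\[
Z(\chi,\lambda)=\prod_{i\in I}\frac{\nu^{X_i}(z_i)}{\pi_{\fs(X_i)}(z_i)}\;\exp\Big(\lambda\sum_{i\in I\cap I'}\Big(\phi(X_i)h(X_i)-\int\phi h\Big)\Big).
\]
Under the unconditioned weights, $\E Z\le e^{\lambda^2n/2}$. Indeed, condition on $I$ and on the observations and weights outside $I'$, which fixes $h$. For $i\in I\cap I'$, the ratio has mean at most one given $X_i$, and the exponential factor has mean at most $e^{\lambda^2/2}$ by Hoeffding's lemma. The product of the remaining ratios has mean at most one.

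By Markov's inequality, $\mathsf p(\chi)Z(\chi,\lambda)\le e^{\lambda^2n/2+\eta n}$ for all $\chi$ and $\lambda$, except with probability $3e^{-\eta n}$. Conditioning the weights multiplies this probability by at most $n+1$.

Color each leaf $B$ with approximations of $\nu_B^*$ and of the value of $\varphi$. Let $\chi$ be given by Lemma~\ref{lem:dict}. Passing to $\chi$ changes $\log Z$ by $o(n)$. With \eqref{eq:smooth} we obtain, w.h.p.\ and for all $\varphi$,
\begin{equation}\label{eq:master}
\Lambda-\mathcal H+\lambda\sum_{i\in I\cap I'}\Big(\varphi(X_i)h(X_i)-\int\varphi h\Big)\le\sum_vb_v+C\eta n.
\end{equation}
Insert \eqref{eq:covered} and take $\lambda=\pm\sqrt\eta$.\qed

\subsection{Proof of Proposition~\ref{prop:approx} (The last cuts)}\label{app:approx}

\begin{lemma}\label{lem:bigleaves}
For small $\delta$, w.h.p.\ the concentrated leaves of $\cT_\delta$ of size greater than $\ell/2$ hold at most $Cn/\log(1/\delta)$ observations.
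\end{lemma}

\begin{proof}
Take $\beta\le\delta$ from Proposition~\ref{prop:budget} with $\eta=1/4$. Let $\pi^\circ$ be the law of the class when the response is standard Laplace. Since the noise density is bounded,
\[
|I|H(\nu_I)-\Lambda\le\sum_{i\in I}\log\frac{\pi_{\fs(X_i)}(z_i)}{\pi^\circ(z_i)}\le\sum_{i\in I}(C+|Y_i|)\le Cn.
\]
The $J_v$ of the enlarged tree sum to $|I|H(\nu_I)-\mathcal H$. So \eqref{eq:master} with $\lambda=0$ gives $\sum_{\cT_\delta}J_v\le\sum_{\cT_\delta}b_v+Cn$. Call a cut \emph{wide} if both children are larger than $\ell/2$. There are at most $2n/\ell$ wide cuts, with total budget at most $2n$. Applying Proposition~\ref{prop:budget} to the other cuts yields $\sum_{\rm wide}J_v\le Cn$, with $C$ independent of $\delta$.

For $i$ in a leaf $B$, write $\log(\nu_B(z_i)/\nu_I(z_i))$ as the sum of its increments along the path of $i$. Let $V_i$ be the part due to wide cuts, so that $\sum_iV_i=\sum_{\rm wide}J_v$.

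We claim $\sum_ie^{-V_i}\le|I|$. For a node $S$ and a class $z$, sum $e^{-V_i}$ over the observations of class $z$ in $S$, counting only the increments below $S$. By induction from the leaves, this sum is at most $|S|\nu_S(z)$. The induction step is immediate at a cut that is not wide. At a wide cut, each child $P$ contributes at most $(\nu_S(z)/\nu_P(z))|P|\nu_P(z)=|P|\nu_S(z)$. This proves the claim. Since $V^+\le V+e^{-V}$, we get $\sum_iV_i^+\le Cn$.

On the path to a leaf larger than $\ell/2$, a cut that is not wide discards $k\le\ell/2$ observations out of $m$. It adds at most $\log\frac m{m-k}\le\frac k{m-k}$ for each of the $m-k$ others. The discarded children are disjoint, so these increments total at most $n$. Thus $\sum_{|B|>\ell/2}|B|\KL(\nu_B\|\nu_I)\le Cn$.

In a concentrated leaf, bins covering an interval of length at most $3\delta$ have mass at least $1-\delta$. W.h.p.\ every such interval has mass at most $C\delta$ in $I$. Hence $\KL(\nu_B\|\nu_I)\ge(1-\delta)\log\frac1{C\delta}-\log2$, which proves the lemma.
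\end{proof}

\begin{lemma}\label{lem:bottom}
There is an event, determined by the inputs and of probability tending to one, on which the following holds. Let $B$ be a node with $|B|\le\ell/2$ and $\mu(B)\ge n^{-2}$, and let $i\in B$. Follow the path of $i$ from $B$ to the first node of size at most $s$. Given the data, the weights and the permutations above $B$, that node has expected volume at most $(s+1)\mu(B)/|B|$.
\end{lemma}

\begin{proof}
Fix a split $P\cup Q$ of a set of $m\le\ell/2$ observations, with $|P|=k$. Each feature separates $P$ from $Q$ with probability at least $2^{-m}\ge d^{-0.35}$. Given that it does, the part of $[0,1]$ on the side of $P$ of the midpoint threshold has mean length $(k+1/2)/(m+1)$, because ranks and order statistics are independent. There are at most $(2n+1)^\ell$ pairs $(P,Q)$. By the Chernoff and Hoeffding bounds, w.h.p.\ each pair is separated by at least $\sqrt d$ features, and the average length over these features is at most $(k+1/2)/(m+1)+\ell^{-2}$. This is the event.

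Consider $B$ or a node below it. The responses have a density, and distinct splits give non-proportional linear forms in \eqref{eq:gain}. So almost surely one split has the largest gain among all splits of the node. Except with probability $(1-\gamma)^{\sqrt d}$, some candidate separates it. The chosen feature is then uniform among all separating features.

Since $\mu(B)\ge n^{-2}$, at most $2\ell^2\log n+\ell$ sides of the current cell are shorter than $1-\ell^{-2}$. These make up a fraction $o(\ell^{-2})$ of the separating features. A child of size $k$ thus receives an expected share of the volume of at most $(k+1/2)/(m+1)+O(\ell^{-2})$. Let $G$ be the volume of the current node of $i$, divided by its size plus one. At each cut, the conditional mean of $G$ is multiplied by at most
\[
\frac{k+1/2+O(1/\ell)}{k+1}+(m+1)(1-\gamma)^{\sqrt d}\le1.
\]
So $G$ is a supermartingale, and optional stopping concludes.
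\end{proof}

Apply Propositions~\ref{prop:budget} and~\ref{prop:transfer} with $I'=\{1,\dots,n\}$, $h=1$ and arbitrary $\eta$. They give
\begin{equation}\label{eq:vol}
\sum_{B\text{ leaf of }\cT_\delta}\big|\,\mu(B)-|B|/|I|\,\big|\to0\quad\text{in probability}.
\end{equation}
Call a leaf \emph{good} if it is concentrated, $|B|\le\ell/2$ and $\mu(B)\ge n^{-2}$. Leaves that violate the last condition have total volume at most $1/n$. By Lemmas~\ref{lem:prune} and~\ref{lem:bigleaves} and by \eqref{eq:vol}, w.h.p.\ the leaves that are not good carry a fraction at most $C/\log(1/\delta)$ of the observations and of the volume. Set $\varphi=0$ on them.

On a good leaf $B$, let $\varphi$ be the value of $g$ at a point of the interval of concentration. At most $\delta|B|$ responses lie outside this interval. By Lemma~\ref{lem:bottom}, their nodes of size at most $s$ have expected total volume at most $(s+1)\delta\mu(B)$. Everywhere else in the cell, the tree predicts a value in the interval. The expectation in Proposition~\ref{prop:approx} is therefore at most $C/\log(1/\delta)+C\delta+o(1)$.\qed

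\subsection{Proofs of Sections~\ref{sec:cons} and~\ref{sec:interp} (Main results)}

\begin{proof}[Proof of Theorem~\ref{th:law}]
Scale $g$ so that Proposition~\ref{prop:approx} applies, and put $G(x)=\E[g(Y)|X=x]$. Let $T$ and $T'$ be the predictions of trees built from independent $\Theta$ and $\Theta'$, and put $h=(g(T')-G)/2$. The quantity to be bounded equals $2\E\int(g(T)-G)h$.

Let $I'$ be the set of observations left out by the second tree. Given $\Theta'$, the function $h$ is determined by the observations outside $I'$. The set $I_0=I\cap I'$ has size at least $n/C$ w.h.p. With $\varphi$ from Proposition~\ref{prop:approx},
\begin{align*}
|I_0|\int(g(T)-G)h={}&|I_0|\int(g(T)-\varphi)h+\sum_{I_0}\big(\varphi(X_i)-g(Y_i)\big)h(X_i)\\
&+\sum_{I_0}\Big(\int\varphi h-\varphi(X_i)h(X_i)\Big)+\sum_{I_0}\Big(g(Y_i)h(X_i)-\int Gh\Big).
\end{align*}
Given $w$, $\Theta'$ and the observations outside $I'$, the last sum has independent, bounded, centered terms. It is therefore $O_P(\sqrt n)$. The third term is $o_P(n)$ by Propositions~\ref{prop:budget} and~\ref{prop:transfer}. Proposition~\ref{prop:approx} controls the first two. Since $|\int(g(T)-G)h|\le2$, we may take expectations and let $n\to\infty$, then $\delta\to0$.
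\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cons}]
Responses and predictions lie in a fixed compact interval. Theorem~\ref{th:law} with $g(y)=y$ on this interval gives consistency. With $g(y)=y^2$ it then gives $\E\operatorname{Var}_\Theta f_n(X,\Theta)\to\sigma^2$. Finally, $\mathcal R(f_{M,n})=\mathcal R(f_{\infty,n})+M^{-1}\E\operatorname{Var}_\Theta f_n(X,\Theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:interp}]
We have $f_n(X_i,\Theta)=Y_i$ whenever $w_i>0$. Under the bootstrap this has probability at least $1-1/e>1/2$, so the median interpolates.

Fix $t>0$. Both $\P(\varepsilon\le t)$ and $\P(\varepsilon\ge-t)$ exceed $1/2$. Apply Theorem~\ref{th:law} to the piecewise linear functions equal to $1$ below $u$ and to $0$ above $u+t$, for the finitely many $u\in t\mathbb Z$ with $|u|\le F+3t$. W.h.p., more than half of the trees predict below $\fs(X)+3t$, and more than half predict above $\fs(X)-3t$. This proves convergence in probability, and in $L^2$ for bounded noise.

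With subsampling ratio $\rho$, the training error of $f_{\infty,n}$ at every point is at most $1-\lfloor\rho n\rfloor/n$ times the range of $Y$. Theorem~\ref{th:cons} holds for each $\rho<1$, so a diagonal sequence $\rho_n\to1$ has both required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:class}]
Interpolation follows as above. The excess error probability is at most $2\mathcal R(f_{\infty,n})^{1/2}$, so it suffices to bound the risk. Lemma~\ref{lem:prune} and Propositions~\ref{prop:budget} and~\ref{prop:transfer} hold for binary responses. Let $\cT^+$ extend $\cT_\delta$ below its concentrated leaves, until the nodes are pure.

In a mixed node $S$ of size $m$, let the label of smaller total weight have weight share $u\le1/2$. Suppose that it is carried by $r$ observations of average weight $\bar w$. Call the node \emph{easy} if $\binom mr\le\sqrt d$. Since $m\le d^{1/3}$, Lemma~\ref{lem:avail} shows that an easy node is split into two pure children. Then $J_v\ge\log\binom mr$, so $b_v\le J_v+o(\ell)$ by \eqref{eq:rank} if the cut is small. Easy nodes are disjoint, so the large ones have total budget at most $n/\ell$.

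At any other mixed node, $k=\lfloor\ell/(2\log(em/r))\rfloor$ lies in $[1,r]$. The $k$-subsets of the $r$ observations have density at least $(r/(em))^k\ge d^{-1/2}$. W.h.p.\ all weights are at most $\log n$, so a fraction at least $1/(2\log n)$ of these subsets weigh at least $k\bar w/2$. By Lemma~\ref{lem:avail} and $m/r\le\bar w/u$, the chosen cut has gain
\[
\Delta\ge k\bar w/8\ge\ell/(C\log(1/u)).
\]
The refined Pinsker inequality of \cite{ow2005} bounds the divergence of Bernoulli$(u')$ from Bernoulli$(u)$ below by $(u'-u)^2\log((1-u)/u)/(1-2u)$. This is at least $(u'-u)^2\log(1/u)/C$. The cut therefore lowers the weighted entropy $W_SH_2(u)$ by at least $\Delta\log(1/u)/C\ge\ell/C$.

The concentrated leaves of $\cT_\delta$ hold at most $\delta n$ observations with the less frequent label, whose total weight is at most $C\sqrt\delta\,n$. By concavity, their total weighted entropy is at most $C\delta^{1/3}n$. So at most $C\delta^{1/3}n/\ell$ of the added cuts are not easy. As easy cuts are final, $\cT^+$ has $O(n/\ell)$ cuts. By Proposition~\ref{prop:budget}, it satisfies the hypothesis of Proposition~\ref{prop:transfer} with $\eta=C\delta^{1/3}$.

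Let $\varphi$ be the common label on the pure leaves of $\cT^+$, and $0$ elsewhere. The other leaves hold at most $C\delta n$ observations. By Proposition~\ref{prop:transfer} with $h=1$, their volume is at most $C\delta^{1/6}$ with probability at least $1-\eta-o(1)$. The decomposition in the proof of Theorem~\ref{th:law}, with $g(y)=y$, now gives $\limsup_n\mathcal R(f_{\infty,n})\le C\delta^{1/6}$. Let $\delta\to0$.
\end{proof}

\end{document}
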